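\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\uu}{\mathfrak u}

\begin{document}

\begin{center}
{\bf\Large Nonlinear stability and instability of the real finite-gap Sine-Gordon solutions of arbitrary genus}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\tableofcontents

\section{Introduction. The stability problem for multiphase solutions.}

For every $g\ge1$ the Sine-Gordon (SG) equation
$$u_{tt}-u_{xx}+\sin u=0$$
has exact quasiperiodic solutions with $g$ phases, attached to hyperelliptic curves of genus $g$. They were constructed in \cite{KK}. The real ones were singled out in \cite{Ch}, and the tori which they fill were described in \cite{DN,EF,GN}. These solutions are nonlinear superpositions of trains of kinks, antikinks, breathers and radiation.

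Their stability is much less understood. For $g=1$ the linear problem is solved: the subluminal rotational waves are the only spectrally stable periodic traveling waves \cite{JMMP} (see also \cite{DMS}). Forest and McLaughlin \cite{FM} took up the multiphase problem at the level of the formal Whitham equations, and pointed out the difficulties which appear for $g>1$. The two-phase case was then worked out, at the same formal level, in \cite{EFM}. There the kink--kink trains were found to be stable, and the breather and kink--radiation trains unstable.

Nonlinear stability on the whole line is known for localized solutions, such as the kink \cite{HPW} and the two-solitons \cite{MP}. A wave train under a localized perturbation is neither localized nor periodic, so the usual variational theory does not apply to it. For Hamiltonian equations this obstacle has been overcome for plane waves \cite{Zh,BGR} and, recently, for the cnoidal waves of KdV \cite{BR}. All of these waves have one phase.

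\medskip\noindent
{\bf\Large Problem}: Decide, for every genus and in terms of the spectral data, which real finite-gap SG solutions are stable under localized perturbations.
\medskip

We solve this problem for all nonsingular spectral curves, for the nonlinear equation and in the energy space. The answer is that {\bf a solution is stable, up to a modulation of its phases, if and only if all its branch points are real and one sign condition holds} (Theorem \ref{t4}). For $g=1$ the sign condition says that the wave is subluminal. The stable class contains all $2^g$ real tori of such a curve, including those on which kinks and antikinks keep colliding. Even a large perturbation leaves such a solution a modulated train for all time. All other solutions are exponentially unstable. To our knowledge, no nonlinear stability theorem on the line was available for multiphase SG waves.

The stability proof rests on an exact conservation law. We adjoin to $u$ the solutions of $g-1$ B\"acklund equations, and show that together with $u$ they are global coordinates on the real torus. In these coordinates an arbitrary SG solution becomes a modulated finite-gap solution, and a positive quadratic form in the gradient of the modulation is conserved (Theorem \ref{t1}). For $g=1$ this is Bogomolny's completion of the square \cite{Bo}. For self-adjoint Jacobi matrices the distance to an isospectral torus is controlled by the sum rules of \cite{DKS}. The SG Lax operator is not self-adjoint, and we argue instead with the signs of a real polynomial on the spectral bands, which were introduced in \cite{GN} to label the tori. B\"acklund transformations were applied to the stability of SG solitons in \cite{MP}. The unstable modes are squared eigenfunctions, as in \cite{FM,DMS}.

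\section{Real finite-gap solutions of the Sine-Gordon equation. Known facts.}

\subsection{The Lax pair. B\"acklund angles.}

Put $\partial_\pm=\partial_x\pm\partial_t$, $x^\pm=(x\pm t)/2$ and $u_\pm=\partial_\pm u$. The equation becomes $\partial_+\partial_-u=\sin u$. By a solution we mean a real one of class $C(\R;H^1_{loc})\cap C^1(\R;L^2_{loc})$. The nonlinearity is Lipschitz, so the Cauchy problem is globally well posed in this class, with unit speed of propagation. Perturbations are measured by
$$\|v(t)\|=\|v(\cdot,t)\|_{H^1(\R)}+\|v_t(\cdot,t)\|_{L^2(\R)}.$$

SG is the compatibility condition of the system $\partial_+\psi=U\psi$, $\partial_-\psi=V\psi$, where $k\in\C\setminus\{0\}$ and
\begin{equation}\label{lax}
U=\frac{iu_+}{2}\begin{pmatrix}1&0\\0&-1\end{pmatrix}-\frac k2S(0),\quad
V=-\frac1{2k}S(u),\quad
S(u)=\begin{pmatrix}0&e^{iu}\\e^{-iu}&0\end{pmatrix}.
\end{equation}
The matrix $S$ is Hermitian. Hence, with $e=\psi/|\psi|$,
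\begin{equation}\label{norm}
\partial_+\log|\psi|=-\tfrac12\Re k\,\langle S(0)e,e\rangle,\qquad
\partial_-\log|\psi|=-\tfrac12\Re k^{-1}\langle S(u)e,e\rangle .
\end{equation}

For $k>0$ the system preserves the condition $|\psi_1|=|\psi_2|$. If we write $\psi_1/\psi_2=e^{iA}$, then $\langle S(u)e,e\rangle=\cos(A-u)$, and the angle $A$ solves the B\"acklund equations
\begin{equation}\label{back}
\partial_+A=u_++k\sin A,\qquad \partial_-A=k^{-1}\sin(A-u).
\end{equation}
On the line $t=0$ they give
\begin{equation}\label{backx}
A_x=\tfrac12\left(u_++k\sin A+k^{-1}\sin(A-u)\right).
\end{equation}

Every solution of (\ref{backx}) extends uniquely to a solution of (\ref{back}) on the plane. For smooth $u$ this is the Frobenius theorem. In general we approximate the Cauchy data by smooth data and keep $A(0,0)$ fixed. The angles converge locally uniformly, first on $t=0$ by (\ref{backx}) and then everywhere by the second equation in (\ref{back}). By (\ref{back}) their first derivatives converge in $C(\R;L^2_{loc})$.

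\subsection{The real tori.}

The spectral data are a pair $(R,b)$. Here $R(\lambda)$ is a real monic polynomial of degree $2g$ with simple roots, positive for $\lambda\le0$, and $b$ is one of the two square roots of $R(0)$. For polynomials, the bar, $\Re$ and $\Im$ act on the coefficients. Consider the pairs $(f,G)$ such that $f$ is real of degree at most $g-1$, $G$ is complex monic of degree $g$, and
\begin{equation}\label{M}
G\bar G-\lambda f^2=R .
\end{equation}
Let $f_m$ denote the coefficient of $\lambda^m$ in $f$, and define
$$e^{iu}=b/G(0),\qquad P_+=f_{g-1},\qquad P_-=-f_0/b.$$
The set of these pairs carries two commuting flows:
\begin{equation}\label{flows}
\begin{aligned}
\partial_+f&=\Im G,&\partial_+G&=i(\lambda f-P_+G),\\
\partial_-f&=\lambda^{-1}\Im(e^{iu}G),\qquad&\partial_-G&=ie^{-iu}f .
\end{aligned}
\end{equation}
Comparing the highest and the lowest coefficients, we get
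\begin{equation}\label{P}
\partial_\pm u=P_\pm,\qquad \partial_-P_+=\partial_+P_-=\sin u,
\end{equation}
so $u$ solves SG. With $\lambda=k^2$, the equations (\ref{flows}) say that $\partial_+L=[U,L]$ and $\partial_-L=[V,L]$, where
$$L=\begin{pmatrix}ikf&-\bar G\\-G&-ikf\end{pmatrix},\qquad L^2=R\cdot\mathrm{Id}.$$
Thus the Lax pair preserves the eigenlines of $L$.

The solutions obtained in this way are the real finite-gap solutions with nonsingular curve of genus $g$. The zeroes of $G$ give the usual divisor. In the terminology of \cite{GN}, where $\lambda$ has the opposite sign, $\pm f$ is the admissible polynomial.

We use one result of the known theory \cite{Ch,DN,EF,GN}:

{\it Each connected component $\T$ of the set (\ref{M}) is a compact smooth submanifold of the space of coefficients. The Abel map identifies it with a torus $\R^g/\Lambda$, on which the flows (\ref{flows}) are constant vector fields $W_+,W_-$.}

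So the finite-gap solutions are
$$u^0=\uu(z^0),\qquad z^0=z_*+x^+W_++x^-W_-,$$
where $\uu:\R^g\to\R$ is smooth and $e^{i\uu}$ is $\Lambda$-periodic. In particular $\nabla\uu$ is bounded and Lipschitz.

\begin{definition}
The data $(R,b)$, together with their tori and solutions, are of {\bf kink type} if all roots of $R$ are real and $(-1)^gb>0$.
\end{definition}

For $g=1$ we have $u_-=-u_+/b$, so $b<0$ means that $|u_t|\le|u_x|$. The roots are real exactly for the rotational waves.

\begin{definition}\label{stab}
The solution $u^0=\uu(z^0)$ is {\bf stable up to phase modulation} if for every $\delta>0$ there is $\varepsilon>0$ with the following property. Each solution $u$ with $\|(u-u^0)(0)\|\le\varepsilon$ can be written as $u=\uu(z^0+\varphi)+r$, where $\varphi$ is $\R^g$-valued and
$$\|\varphi(\cdot,0)\|_{L^2}+\sup_{t\ge0}\left(\|\varphi_x\|_{L^2}+\|\varphi_t\|_{L^2}+\|r(t)\|\right)\le\delta .$$
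\end{definition}

This inequality gives $\|\varphi(\cdot,t)\|_{L^2}\le\delta(1+t)$, and therefore
\begin{equation}\label{lin}
\|(u-u^0)(t)\|\le C\delta(1+t).
\end{equation}
It also gives orbital stability on bounded intervals, uniformly in time. Indeed, $\varphi$ varies by at most $\delta\sqrt\ell$ on an interval of length $\ell$. So on this interval $(u,u_t)$ is within $C(1+\ell)\delta$, in $H^1\times L^2$, of a finite-gap solution from the same torus.

\subsection{The spectral curve. Growth of the eigenfunctions.}

Let $\Gamma$ be the compact Riemann surface $\eta^2=\lambda R(\lambda)$, and let $\sigma(\lambda,\eta)=(\lambda,-\eta)$. The antiholomorphic involution $\tau(\lambda,\eta)=(\bar\lambda,-\bar\eta)$ fixes exactly $\infty$ and the points lying over
$$\Sigma=\{\lambda\in\R:\ \lambda R(\lambda)\le0\}.$$

There are unique $\sigma$-odd harmonic functions $h_+$ on $\Gamma\setminus\{\infty\}$ and $h_-$ on $\Gamma\setminus\{0\}$ such that
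\begin{equation}\label{h}
h_+=\Re\frac{\eta}{2\lambda^g}+o(1)\ \ (\lambda\to\infty),\qquad
h_-=\Re\frac{\eta}{2b\lambda}+o(1)\ \ (\lambda\to0).
\end{equation}
Both vanish at those branch points where they are regular, and $h_\pm\circ\tau=-h_\pm$ by uniqueness. Each is the real part of the integral of a meromorphic differential $dp_\pm$, whose only singularity is a double pole. These are real-normalized differentials in the sense of \cite{GK}. We put $h=h_++h_-$.

\begin{lemma}\label{l1}
Let $k\ne0$, $y^2=R(k^2)$ and $\gamma=(k^2,ky)\in\Gamma$. Let $\psi\ne0$ solve the Lax pair of $u^0$, with $L\psi=y\psi$. Then, uniformly in $x,t$,
$$\log|\psi(x,t)|=\log|\psi(0,0)|+x^+h_+(\gamma)+x^-h_-(\gamma)+O(1).$$
\end{lemma}

This is the Floquet property of the Baker--Akhiezer function. Since we need the estimate from both sides, we prove it in Appendix 1.

\section{Tori of kink type. Angle coordinates.}

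We begin with the meaning of the sign condition.

\begin{lemma}\label{l2}
The function $h$ has no zeroes over $\C\setminus\Sigma$ if and only if $(R,b)$ is of kink type.
\end{lemma}

\begin{proof}
The domain $\C\setminus\Sigma$ is connected. If $R$ has a nonreal root, this domain contains a branch point, so its preimage in $\Gamma$ is connected too. The odd function $h$ then has a zero there.

Suppose that all roots are real. Then $\eta$ has a single-valued branch on $\C\setminus\Sigma$ with $\eta\sim\lambda^g\sqrt\lambda$ at infinity, where $\Re\sqrt\lambda>0$. Near $0$ this branch is $(-1)^g|b|\sqrt\lambda\,(1+O(\lambda))$. On this sheet $h$ is harmonic, it vanishes on $\Sigma\setminus\{0\}$, and
$$h=\tfrac12\Re\sqrt\lambda+o(1)\ \text{ at }\infty,\qquad
h=\tfrac12(-1)^g\operatorname{sgn}b\,\Re\frac1{\sqrt\lambda}+o(1)\ \text{ at }0 .$$
If $(-1)^gb<0$, then $h$ changes sign on the sheet. If $(-1)^gb>0$, then $h>0$ on the sheet by the minimum principle.
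\end{proof}

From here to the end of Section 4 the data are of kink type. Let $0<E_1<\dots<E_{2g}$ be the roots of $R$, and fix a torus $\T$.

The numbers $f(E_m)$ are nonzero. Otherwise $G(E_m)=0$ by (\ref{M}), and $E_m$ would be a multiple root of $R$. Hence their signs are constant on $\T$. These signs are the topological type of \cite{GN}.

Choose one point in each inner gap, and a square root over it:
$$\lambda_j=k_j^2\in(E_{2j},E_{2j+1}),\quad k_j>0,\quad y_j^2=R(\lambda_j),\qquad j=1,\dots,g-1.$$
By (\ref{M}), $|G(\lambda_j)|^2=y_j^2+k_j^2f(\lambda_j)^2>0$. So the formula
\begin{equation}\label{A}
e^{iA_j}=-\frac{y_j+ik_jf(\lambda_j)}{G(\lambda_j)}
\end{equation}
defines smooth angles on $\T$. The vector $(e^{iA_j},1)$ is an eigenvector of $L(k_j)$ with eigenvalue $y_j$. Therefore $A_j$ solves (\ref{back}), with $k=k_j$, along the flows.

\begin{lemma}\label{l3}
The map $\Theta=(u,A_1,\dots,A_{g-1}):\T\to(\R/2\pi\mathbb Z)^g$ is a diffeomorphism.
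\end{lemma}

\begin{proof}
It is enough to show that $\Theta$ is an injective immersion. Let $(\delta f,\delta G)$ be either the difference of two points with the same image, or a tangent vector killed by $d\Theta$. Let $\delta L$ be the corresponding matrix. Then $(\delta L)^2=T\cdot\mathrm{Id}$, where
$$T=\delta G\,\overline{\delta G}-\lambda(\delta f)^2,\qquad\deg T\le2g-1 .$$

In both cases $\delta G(0)=0$, and $\delta L(k_j)$ annihilates $(e^{iA_j},1)$. Hence
$$T(0)=T(\lambda_1)=\dots=T(\lambda_{g-1})=0.$$
At a root $E_m$, the identity $|G|=\pm\sqrt{E_m}\,f$ holds on all of $\T$ with one and the same sign. In both cases it gives $|\delta G|\ge\sqrt{E_m}\,|\delta f|$, that is, $T(E_m)\ge0$. Also $T(-1)\ge0$.

Now consider the $g$ disjoint segments
$$[-1,E_1],\ [E_2,E_3],\ \dots,\ [E_{2g-2},E_{2g-1}].$$
The polynomial $T$ is nonnegative at the ends of each segment and vanishes at an interior point. If $T\not\equiv0$, it has at least two zeroes on each segment, counted with multiplicity. This makes $2g$ zeroes, more than the degree allows. So $T\equiv0$. For $\lambda<0$ both terms of $T$ are nonnegative, whence $\delta G=0$ and $\delta f=0$.
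\end{proof}

In the coordinates $\Theta$, introduce two vector fields on $\T$:
$$X_+=\partial_u+\partial_{A_1}+\dots+\partial_{A_{g-1}},\qquad X_-=\partial_u .$$

\begin{lemma}\label{l4}
On the whole torus,
$$X_+P_-=\kappa\,X_-P_+,\qquad \kappa=\frac{(-1)^g}{b}\,\lambda_1\cdots\lambda_{g-1}>0 .$$
\end{lemma}

\begin{proof}
Write $\delta$ for the derivative along $X_-$ and $\delta'$ for the derivative along $X_+$. Put $N=\Im(\bar G\,\delta G)$ and $N'=\Im(\bar G\,\delta'G)$. These polynomials have degree at most $2g-1$. Differentiating (\ref{M}), (\ref{A}) and the relation $G(0)=be^{-iu}$, we find
$$\Re(\bar G\,\delta G)=\lambda f\,\delta f,\qquad
\delta A_j=\frac{k_jy_j\,\delta f-N}{G\bar G}(\lambda_j),\qquad
\delta u=-\frac{N(0)}{b^2}.$$
The same formulas hold for $\delta'$ and $N'$. We have $\delta A_j=0$ and $\delta'A_j=\delta u=\delta'u=1$. So the polynomial
$$M=(N'+G\bar G)\,\delta f-N\,\delta'f$$
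satisfies $M(\lambda_j)=0$ and $M(0)=b^2\,\delta'f_0$.

The first of the three formulas gives
$$\lambda f\,(N'\delta f-N\delta'f)=G\bar G\,\Im(\overline{\delta G}\,\delta'G).$$
The polynomials $\lambda f$ and $G\bar G=R+\lambda f^2$ are coprime, because $\lambda f$ vanishes at no root of $R$. Thus $G\bar G$ divides $N'\delta f-N\delta'f$, and the quotient has degree at most $g-2$.

It follows that $M/(G\bar G)$ is a polynomial of degree at most $g-1$, in which the coefficient of $\lambda^{g-1}$ is $\delta f_{g-1}$. It vanishes at all $\lambda_j$, so it equals $\delta f_{g-1}\prod_j(\lambda-\lambda_j)$. At $\lambda=0$ we obtain
$$\delta'f_0=(-1)^{g-1}\lambda_1\cdots\lambda_{g-1}\,\delta f_{g-1}.$$
Since $P_+=f_{g-1}$ and $P_-=-f_0/b$, this is the required identity.
\end{proof}

\section{The conservation law. Nonlinear stability.}

Lift $\Theta$ to a diffeomorphism $\R^g\to\R^g$ with first component $\uu$, and keep the same name for the lift. Its derivative is periodic, so $\Theta^{-1}$ is Lipschitz. The next theorem requires no closeness of $u$ to the torus.

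\begin{theorem}\label{t1}
Let $u$ be any SG solution, and let $A_j$ be any solutions of (\ref{back}) with $k=k_j$. Put
$$z=\Theta^{-1}(u,A_1,\dots,A_{g-1}),\qquad \rho_\pm=u_\pm-P_\pm(z).$$
Then
\begin{equation}\label{z}
u=\uu(z),\qquad\partial_\pm z=W_\pm+\rho_\pm X_\pm(z),
\end{equation}
\begin{equation}\label{law}
\partial_t\left(\kappa\rho_+^2+\rho_-^2\right)=\partial_x\left(\kappa\rho_+^2-\rho_-^2\right).
\end{equation}
The integral of $\kappa\rho_+^2+\rho_-^2$ over $[x_1,x_2]$ at time $t$ is at most its integral over $[x_1-|t-t'|,x_2+|t-t'|]$ at time $t'$. In particular, its integral over $\R$ does not depend on $t$.
\end{theorem}

\begin{proof}
By the approximation in Section 2.1 we may assume that $u$ is smooth. By (\ref{back}),
$$\partial_+(u,A_j)=(u_+,\ u_++k_j\sin A_j),\qquad
\partial_-(u,A_j)=(u_-,\ k_j^{-1}\sin(A_j-u)).$$
In the coordinates $\Theta$, the fields $W_\pm$ are given by the same expressions with $P_\pm$ in place of $u_\pm$. Subtraction gives (\ref{z}).

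By (\ref{P}), $W_-P_+=W_+P_-=\sin\uu$. Put $\beta=(X_-P_+)(z)$. Then (\ref{z}) and Lemma \ref{l4} give
\begin{align*}
\partial_-\rho_+&=\sin u-W_-P_+-\rho_-X_-P_+=-\beta\rho_-,\\
\partial_+\rho_-&=\sin u-W_+P_--\rho_+X_+P_-=-\kappa\beta\rho_+ .
\end{align*}
Hence $\partial_-(\kappa\rho_+^2)=\partial_+(\rho_-^2)$, which is (\ref{law}). Since $\kappa>0$, the density dominates the absolute value of the flux. Integration over a trapezoid with characteristic sides gives the inequality.
\end{proof}

It remains to choose the angles at $t=0$ so that $\rho_\pm$ are small. Let $u^0$ be a solution on $\T$, let $A_j^0$ be its angles (\ref{A}), and put $v=u-u^0$.

\begin{lemma}\label{l5}
There are $\varepsilon_0,C>0$, depending only on $\T$ and the $\lambda_j$, with the following property. Suppose that the $H^1\times L^2$ norm of $(v,v_t)|_{t=0}$ is at most $\varepsilon_0$ on every interval of unit length. Then (\ref{backx}) with $k=k_j$ has a solution $A_j=A_j^0+\alpha$ such that
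$$\|\alpha\|_{L^2}\le C\|v(0)\| .$$
If $z^0$ modulo $\Lambda$ and the data of $v$ have a common period in $x$, then $\alpha$ has this period, and the same inequality holds with norms taken over one period.
\end{lemma}

\begin{proof}
We omit the index $j$. The equation for $\alpha$ is
$$\alpha'=c(x)\alpha+\tfrac12\partial_+v+n(x,\alpha),\qquad
c=\tfrac12\left(k\cos A^0+k^{-1}\cos(A^0-u^0)\right),$$
where $|n|\le C(|v|+\alpha^2)$ and $|\partial_\alpha n|\le C(|v|+|\alpha|)$.

Let $\psi$ be the eigenfunction with $\psi_1/\psi_2=e^{iA^0}$. By (\ref{norm}), $c=-2\partial_x\log|\psi|$. Lemma \ref{l1} then gives
$$\int_{x'}^xc=-h(\gamma)(x-x')+O(1),\qquad\gamma=(\lambda_j,k_jy_j),$$
and $h(\gamma)\ne0$ by Lemma \ref{l2}. So $\partial_x-c$ has a Green's function with $|K(x,x')|\le Ce^{-|h(\gamma)||x-x'|}$.

For small $\varepsilon_0$, the map
$$\alpha\mapsto\int K(x,x')\left(\tfrac12\partial_+v+n(x',\alpha)\right)dx'$$
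is a contraction of a ball $\|\alpha\|_{L^\infty}\le C_1\varepsilon_0$. By Young's inequality, its iterates starting from $0$ satisfy
$$\|\alpha_{m+1}\|_{L^2}\le C\|v(0)\|+C\varepsilon_0\|\alpha_m\|_{L^2}.$$
This gives the estimate for the fixed point. In the periodic case the iterates are periodic, and Young's inequality holds over a period with the same constant.
\end{proof}

\begin{theorem}\label{t2}
Let $u^0=\uu(z^0)$ be of kink type. Let $u$ be a solution, and put $v=u-u^0$.

1. There are $\varepsilon_0,C>0$, depending only on the torus, such that $\|v(0)\|\le\varepsilon_0$ implies $u=\uu(z^0+\varphi)$ with
$$\|\varphi(\cdot,0)\|_{L^2}+\sup_{t\in\R}\left(\|\varphi_x\|_{L^2}+\|\varphi_t\|_{L^2}\right)\le C\|v(0)\| .$$
It is enough to assume smallness on every interval of unit length. In the periodic situation of Lemma \ref{l5}, the estimate holds over one period, with constants independent of the period.

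2. If $\|v(0)\|$ is finite, however large, then $u=\uu(z^0+\varphi)$ with
$$\sup_{t\in\R}\left(\|\varphi_x\|_{L^2}+\|\varphi_t\|_{L^2}\right)<\infty .$$
\end{theorem}

\begin{proof}
For the first part, take the angles of Lemma \ref{l5}, extend them to all $t$, and put $\varphi=z-z^0$. At $t=0$ we have
$$|\varphi|\le C\Big(|v|+\sum_j|A_j-A_j^0|\Big),\qquad
\rho_\pm=\partial_\pm v-\big(P_\pm(z)-P_\pm(z^0)\big).$$
So the $L^2$ norms of $\varphi$ and $\rho_\pm$ at $t=0$ are at most $C\|v(0)\|$. By Theorem \ref{t1}, the bound for $\rho_\pm$ persists for all $t$. In the periodic case we integrate (\ref{law}) over a period. Finally, $\partial_\pm\varphi=\rho_\pm X_\pm(z)$, and the fields $X_\pm$ are bounded.

The second part follows in the same way, once the $\lambda_j$ and $A_j$ are chosen so that $\rho_\pm(\cdot,0)\in L^2$. We make this choice in Appendix 2.
\end{proof}

\section{Instability of the remaining solutions. Classification.}

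\begin{lemma}\label{l6}
If $(R,b)$ is not of kink type, there is a point $\gamma\in\Gamma\setminus\{0,\infty\}$ with $h(\gamma)=0$ and $h_+(\gamma)>0$.
\end{lemma}

\begin{proof}
By Lemma \ref{l2}, the harmonic function $h$ has a zero over $\C\setminus\Sigma$. Hence it vanishes on an analytic arc lying over $\C\setminus\Sigma$. No point of this arc is fixed by $\tau$. Since $h$ and $h_+$ are $\sigma$-odd, it suffices to show that $h_+$ is not identically zero on the arc.

Consider the meromorphic functions
$$q=dp_-/dp_+,\qquad s=dq/dp_+ .$$
The function $q$ is not constant, because $dp_+$ and $dp_-$ have different poles.

We claim that $q$ and $s$ generate the function field of $\Gamma$. The subfield which they generate defines a holomorphic map $\pi:\Gamma\to\Gamma'$ of some degree $d$, and $dp_+=dq/s=\pi^*\omega$ for a differential $\omega$ on $\Gamma'$. Every preimage of a pole of $\omega$ is a pole of $dp_+$. So $\omega$ has one pole, of some order $m$, and $\pi$ is totally ramified over it. The pole of $dp_+$ then has order $d(m-1)+1$. This order is $2$, so $d=1$. Consequently the map $(q,s)$ is injective outside a finite set.

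The relations $h_\pm\circ\tau=-h_\pm$ give $q\circ\tau=\bar q$ and $s\circ\tau=-\bar s$. Suppose that $h_+$ vanishes on the arc. Then so does $h_-$, and both $dp_\pm$ are purely imaginary along the arc. So $q$ is real and $s$ is purely imaginary there. Hence $(q,s)$ takes the same value at $\gamma$ and at $\tau\gamma$, for every $\gamma$ on the arc. This contradicts injectivity.
\end{proof}

\begin{theorem}\label{t3}
Let $u^0$ be a real finite-gap solution with nonsingular curve which is not of kink type. Then there are $c,\nu>0$ with the following property. For all $\varepsilon>0$ and $t_1>0$ there is a solution $u$, differing from $u^0$ at $t=0$ by smooth compactly supported data, such that
$$\|(u-u^0)(0)\|\le\varepsilon,\qquad\|(u-u^0)(t_1)\|\ge c\,\varepsilon\,e^{\nu t_1}.$$
\end{theorem}

\begin{proof}
{\it The linear mode.} Take $\gamma$ from Lemma \ref{l6} and $\psi$ from Lemma \ref{l1}, and put $\nu=2h_+(\gamma)$. Since $h_-(\gamma)=-h_+(\gamma)$, the quantity $|\psi|^2e^{-\nu t}$ lies between two positive constants on the whole plane.

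By (\ref{lax}), the function $w=\psi_1\psi_2$ satisfies $\partial_+w=-\frac k2(\psi_1^2+\psi_2^2)$ and the linearized equation
\begin{equation}\label{le}
\partial_+\partial_-w=w\cos u^0 .
\end{equation}
The quantities $\psi_1\psi_2$ and $\psi_1^2+\psi_2^2$ vanish together only at $\psi=0$. Therefore
$$c_1e^{\nu t}\le|w|+|w_x|+|w_t|\le C_1e^{\nu t}.$$

{\it Localization.} Let $\ell\ge2t_1+2$. Multiply the Cauchy data of $w$ by a smooth cutoff equal to $1$ on $[-\ell,\ell]$ and to $0$ outside $[-\ell-1,\ell+1]$, with derivative bounded independently of $\ell$. The solution of (\ref{le}) with these data equals $w$ for $|x|\le\ell-|t|$. So its real or its imaginary part, which we call $w_\ell$, satisfies
$$\|w_\ell(0)\|\le C_2\sqrt\ell,\qquad\|w_\ell(t_1)\|\ge c_2\sqrt\ell\,e^{\nu t_1},$$
with $c_2,C_2$ independent of $\ell$ and $t_1$. By d'Alembert's formula and Gronwall's inequality, $|w_\ell|\le C(t_1)$ for $0\le t\le t_1$. Hence $\|w_\ell^2\|_{L^2}\le C(t_1)\sqrt\ell$ for these $t$.

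{\it The nonlinear equation.} Let $u$ have the Cauchy data of $u^0+aw_\ell$, where $a>0$. The difference $r=u-u^0-aw_\ell$ has zero data, and $|r_{tt}-r_{xx}|\le|r|+a^2w_\ell^2$. The energy inequality gives
\begin{equation}\label{rem}
\|r(t_1)\|\le C(t_1)\,a^2\sup_{0\le t\le t_1}\|w_\ell^2\|_{L^2}.
\end{equation}
Take $a=\varepsilon/(C_2\sqrt\ell)$. The right-hand side of (\ref{rem}) tends to $0$ as $\ell\to\infty$. So the theorem holds with $c=c_2/(2C_2)$.
\end{proof}

\begin{theorem}\label{t4}
For a real finite-gap SG solution with nonsingular curve of any genus $g\ge1$, the following are equivalent:
\begin{enumerate}
\item All roots of $R$ are real, and $(-1)^gb>0$.
\item The solution is stable up to phase modulation.
\item The solution operator of the linearized equation (\ref{le}) on $H^1\times L^2$ has norm $O(1+t)$ as $t\to+\infty$.
\end{enumerate}
If these conditions fail, the norm of this operator grows exponentially.
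\end{theorem}

\begin{proof}
Assume condition 1. Theorem \ref{t2} gives condition 2, with $r=0$. By (\ref{lin}) it also gives $\|v(t)\|\le C(1+t)\|v(0)\|$ for small data. The estimate (\ref{rem}) holds with any solution of (\ref{le}) having smooth compactly supported data in place of $w_\ell$. Letting $a\to0$ we get $\|w(t)\|\le C(1+t)\|w(0)\|$ for such solutions, and condition 3 follows by density.

Assume that condition 1 fails. Theorem \ref{t3} with large $t_1$ contradicts (\ref{lin}), so condition 2 fails. The functions $w_\ell$ show that the norm of the solution operator at time $t$ is at least $(c_2/C_2)e^{\nu t}$.
\end{proof}

\section{Appendix 1. Two-sided bounds for the eigenfunctions.}

Here we prove Lemma \ref{l1}. Let $\tilde\Gamma$ be the compact Riemann surface $y^2=R(k^2)$. It covers $\Gamma$ by $(k,y)\mapsto(k^2,ky)$.

The matrix $L(k)$ never vanishes, since otherwise $R$ would have a multiple root. Hence $L+y$ has rank one, and its image is the eigenline of $L$ with eigenvalue $y$. At infinity the same is true of $k^{-2g}(L+y)$. So the eigenline is a holomorphic map $\tilde\Gamma\to\C P^1$, which depends smoothly on the point $z\in\T$.

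Let $\varpi_z$ be the Laplacian of $\log|\xi|$, where $\xi$ is a nonvanishing local holomorphic section of the eigenline. This form does not depend on $\xi$. It is smooth on $\tilde\Gamma$, and it is bounded uniformly in $z$ because $\T$ is compact.

Fix $(x,t)$ and consider on $\tilde\Gamma$ the function
$$F=\log\frac{|\psi(x,t)|}{|\psi(0,0)|}-x^+h_+-x^-h_- .$$
Locally $\psi$ can be chosen to depend holomorphically on $(k,y)$. So for $k\ne0,\infty$ the Laplacian of $F$ is $\varpi_{z^0(x,t)}-\varpi_{z^0(0,0)}$.

As $k\to\infty$, we have $k^{-2g}L=-S(0)+O(k^{-1})$. So the unit eigenvector $e$ is within $O(k^{-1})$ of an eigenvector of the Hermitian matrix $S(0)$, and
$$\langle S(0)e,e\rangle=-y/k^{2g}+O(k^{-2}).$$
As $k\to0$, we have $L=-bS(u)+O(k)$, and in the same way
$$\langle S(u)e,e\rangle=-y/b+O(k^2).$$
Substitute these in (\ref{norm}) and compare with (\ref{h}). We find that $F\to0$ at the points over $k=0$ and $k=\infty$.

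The singularities of $F$ are therefore removable. Thus $F$ is a function on a compact surface which vanishes at a point and whose Laplacian is bounded independently of $(x,t)$. Green's formula bounds $|F|$ independently of $(x,t)$. \qed

\section{Appendix 2. Perturbations of arbitrary size.}

Let $(R,b)$ be of kink type and $\|v(0)\|<\infty$. We work at $t=0$, and we construct angles for which $\rho_\pm\in L^2$.

{\it Choice of the points $\lambda_j$.} Consider the operators
$$\mathcal L(k)=\partial_x-\tfrac12(U+V):H^1(\R;\C^2)\to L^2(\R;\C^2)$$
for $k$ in the connected domain $\Re k>0$, $k^2\notin\Sigma$. For $u^0$ they are invertible, since Lemmas \ref{l1} and \ref{l2} give an exponential dichotomy. Passing from $u^0$ to $u$ adds multiplication by an $L^2$ function, which is compact. So $\mathcal L(k)$ is an analytic family of Fredholm operators of index zero.

Suppose that $\mathcal L(k)\psi=0$ with $\psi\ne0$ and $k\ge1$ real. By (\ref{norm}), $\|\psi\|_{L^\infty}^2\le Ck\|\psi\|_{L^2}^2$. By (\ref{lax}),
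$$\partial_x\langle S(0)\psi,\psi\rangle=-\tfrac k2|\psi|^2+O\left((1+|\partial_+v|)\,|\psi|^2\right).$$
Integration over $\R$ gives $k\le C(1+\sqrt k\,\|\partial_+v\|_{L^2})$. Hence $\mathcal L(k)$ is invertible for large real $k$. By the analytic Fredholm theorem, it is invertible outside a discrete set.

Choose the $k_j$ outside this set. Choose the sign of $y_j$ so that $h(\lambda_j,k_jy_j)>0$.

{\it Choice of the angles.} Fix $j$. For large $\ell$, cut off the data of $v$ so that they vanish on $[-\ell,\ell]$ and are unchanged for $|x|\ge\ell+1$. The resulting data are small. Apply Lemma \ref{l5} to them, once with $y_j$ and once with $-y_j$. We obtain two solutions $\hat A,\check A$ of (\ref{backx}) on $|x|\ge\ell+1$, which differ from the respective unperturbed angles by $L^2$ functions.

Let $\hat\psi,\check\psi$ be corresponding solutions of the linear system on these half-lines. By (\ref{norm}) and Lemma \ref{l1},
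$$\log|\hat\psi|=\tfrac12hx+O(\sqrt{|x|}),\qquad\log|\check\psi|=-\tfrac12hx+O(\sqrt{|x|}),$$
where $h=h(\lambda_j,k_jy_j)>0$.

Let $A_j$ be the solution of (\ref{backx}) on $\R$ which equals $\hat A$ on the left half-line, and let $\psi$ correspond to it. Then $\psi$ decays exponentially at $-\infty$. On the right half-line, $\psi=a\hat\psi+a'\check\psi$. Here $a\ne0$, since otherwise $\psi$ would lie in the kernel of $\mathcal L(k_j)$. Consequently
$$|e^{iA_j}-e^{i\hat A}|=\frac{2|\det(\psi,\hat\psi)|}{|\psi|\,|\hat\psi|}$$
decays exponentially at $+\infty$.

Thus $e^{iA_j}-e^{iA_j^0}\in L^2(\R)$ for every $j$. By Lemma \ref{l3}, $P_\pm$ are smooth $2\pi$-periodic functions of $u,A_1,\dots,A_{g-1}$. Hence $P_\pm(z)-P_\pm(z^0)\in L^2$, and so $\rho_\pm\in L^2$. This completes the proof of Theorem \ref{t2}. \qed

\end{document}
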